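\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=18mm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{df}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\title{On the critical exponents of the Bak--Sneppen model\\ on transitive graphs of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Bak--Sneppen model has a finite upper critical dimension, uniformly over the underlying graph. There is an absolute constant~$D$ such that avalanches have mean-field critical behaviour on every unimodular transitive graph whose balls grow at least like~$n^D$. This includes all Cayley graphs of superpolynomial growth, all regular trees of degree at least three, and~$\Z^d$ with any finite generating set for $d\ge D$. We obtain the exact asymptotics of the mean duration, of the critical tail $An^{-1/2}$ and of the survival probability, as well as the scaling function in the whole critical window. No small parameter is assumed. The proof follows a Nash inequality for the two-point function as the fitness level increases.
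\\[.3cm]\textbf{Keywords:} Bak--Sneppen model, self-organized criticality, critical exponents, transitive graphs.
\\[.3cm]\textbf{MSC2020 subject classifications: 60K35, 82C22, 82C27}
\end{abstract}

\section{Introduction and main results}
\label{s_intro}
In the Bak--Sneppen model~\cite{BAKS}, every vertex of a finite graph carries a number called its \emph{fitness}. One step of the dynamics finds the vertex with the smallest fitness and resamples, independently, the fitnesses of this vertex and of its neighbours. Only the order of the fitnesses matters, and we draw them from the exponential law with mean~$1$. A level~$t$ then corresponds to the level $p=1-e^{-t}$ for uniform fitnesses.

The model was proposed as an example of self-organized criticality, and this claim has two parts. The first is that on a large graph the stationary fitnesses settle above a threshold~$t_c$. Following the programme of Meester and Znamenski~\cite{MZ03,MZ04}, H\'enard~\cite{Hen} recently proved this for tori of every dimension. The second is that the resulting state is critical: the \emph{avalanches}, that is, the excursions of the smallest fitness below~$t_c$, should obey power laws. This paper is about the second part.

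If the neighbours are chosen afresh at random at every step, an avalanche becomes a branching process, and at the threshold it lasts more than~$n$ steps with probability of order~$n^{-1/2}$, see~\cite{FSB,dB}. The same \emph{mean-field} behaviour is expected on~$\Z^d$ above an upper critical dimension. Simulations placed this dimension at~$8$ in~\cite{DMV} and at~$4$ in~\cite{BP}. Our purpose is to prove that it is finite, and that one bound serves for all graphs.

Few rigorous results on avalanches are available. Their critical value on transitive graphs was bounded in~\cite{GMN}. On~$\Z^d$, it is shown in~\cite{Hen} that the transition is sharp and that the mean range at level $t<t_c$ is at most $10/(t_c-t)$. For the one-sided model on~$\Z$, where the range solves a closed equation, \cite{Hen1} finds the asymptotics of the mean range and a polynomial lower bound on the critical tail. Popov and Volkov~\cite{PV} studied the version with two fitness values on arbitrary graphs of bounded degree. Their estimates are uniform in the graph and hold away from the critical point. We know of no published determination of the critical tail exponent on any infinite graph.
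\vspace{3mm}

From now on, $G$ is an infinite, connected, locally finite, vertex-transitive graph with a fixed vertex~$o$. We write $v_G(n)$ for the number of vertices in a ball of radius~$n$, $N[x]$ for the set consisting of~$x$ and its neighbours, and $K=|N[x]|$. We assume that~$G$ is \emph{unimodular}, that is,
\begin{equation}
\label{mtp}
\sum_y A(o,y)=\sum_y A(y,o)
\end{equation}
for every $A:G\times G\to[0,\infty]$ invariant under $\Gamma=\mathrm{Aut}(G)$. This holds for Cayley graphs, for amenable transitive graphs and for local limits of finite transitive graphs; see Chapter~8 of~\cite{LP} for background.

\begin{df}
Give all vertices fitness $+\infty$, resample $N[x]$ at the first step, and then run the Bak--Sneppen dynamics. The \emph{$t$-avalanche} from~$x$ ends with the first step after which all fitnesses exceed~$t$. Its \emph{duration} is its number of steps, and its \emph{range}~$\xi^x_t$ is the set of vertices it resamples. For $x=o$ we denote them by~$\tau_t$ and~$\xi_t$, and we put
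\[
R_t=|\xi_t|,\qquad \chi_t=\IE R_t,\qquad t_c=\sup\{t:\IP[\tau_t=\infty]=0\}.
\]
\end{df}

Our first result gives the critical behaviour below, at and above the threshold.

\begin{theo}
\label{t_main}
There is an absolute constant $D<\infty$ with the following property. If
\begin{equation}
\label{growth}
\inf_{n\ge1}n^{-D}v_G(n)>0,
\end{equation}
then $0<t_c<\infty$, and there are $\alpha,\sigma\in(0,\infty)$, depending on~$G$, such that
\begin{itemize}
\item[(i)] $\displaystyle \IE R_t\sim\frac1{t_c-t}$ and $\displaystyle\IE\tau_t\sim\frac{\alpha}{t_c-t}$ as $t\uparrow t_c$;
\item[(ii)] $\displaystyle\IP[R_{t_c}>n]\sim\sqrt{\frac{2}{\pi\sigma^2n}}$ and $\displaystyle\IP[\tau_{t_c}>n]\sim\sqrt{\frac{2\alpha}{\pi\sigma^2n}}$ as $n\to\infty$;
\item[(iii)] $\displaystyle\IP[\tau_t=\infty]\sim\frac{2}{\sigma^2}(t-t_c)$ as $t\downarrow t_c$.
\end{itemize}
\end{theo}

The three regimes are joined by the scaling function of a near-critical branching process.

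\begin{theo}
\label{t_window}
Assume~\eqref{growth}, and let~$Z$ be a standard normal variable. For every $x\in\R$, with $t_n=t_c+x/\sqrt n$,
\[
\lim_{n\to\infty}\sqrt n\,\IP[R_{t_n}>n]=\lim_{n\to\infty}\sqrt n\,\IP[\tau_{t_n}>\alpha n]
=F(x):=\frac2{\sigma^2}\,\IE(x+\sigma Z)^+ .
\]
\end{theo}

Condition~\eqref{growth} holds whenever~$G$ does not have polynomial growth (see Theorem~\ref{t_TT} below). So the theorems apply to regular trees of degree at least three, and to every Cayley graph of a nonamenable group, of a lamplighter group or of a group of intermediate growth. They also apply to every Cayley graph of~$\Z^d$ with $d\ge D$. Nothing is assumed about~$G$ at small scales, where it may look one-dimensional. In contrast, the standard approaches to mean-field behaviour, such as the lace expansion~\cite{HS} or the method of~\cite{DMPS}, start from a small parameter.

\begin{remark}
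Let finite transitive graphs $G_N$ converge locally to~$G$. For the Bak--Sneppen chain on~$G_N$, the times between successive visits to the set where all fitnesses exceed~$t$ are independent copies of the duration of a $t$-avalanche on~$G_N$. For fixed~$n$ and large~$N$, such a time exceeds~$n$ with probability exactly $\IP[\tau_t>n]$. Thus~(ii) is the power law seen in a long run of a large finite system.
\end{remark}

Both theorems follow from the fact that independent avalanches hardly overlap near the threshold. Let $\tilde\xi^y_t$, $y\in G$, be independent copies of the ranges $\xi^y_t$, independent also of~$\xi_t$, and define the \emph{overlap}
\begin{equation}
\label{def_eps}
\eps(t)=\frac1{\chi_t^2}\,\IE\sum_{y\in\xi_t}|\xi_t\cap\tilde\xi^y_t|\in[0,1].
\end{equation}
The proof of sharpness in~\cite{Hen} keeps a quantity of this kind away from~$1$. We need it to vanish.

\begin{theo}
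\label{t_overlap}
Assume~\eqref{growth}. There is $C<\infty$ such that $\eps(t)\le C(\IE\tau_t)^{-1/8}$ whenever $\IE\tau_t<\infty$.
\end{theo}

\begin{remark}
Our constant~$D$ comes in part from the structure theory of approximate groups, and we do not compute it. The prediction of~\cite{BP} corresponds to $D=5$ in Theorem~\ref{t_main}, which we do not prove. Nonunimodular graphs are not covered either.
\end{remark}

Here is the idea of the proof of Theorem~\ref{t_overlap}. In the variable $s=\ln\IE\tau_t$, the normalized two-point function is a Markov kernel~$P_s$ which evolves by convolution with itself, minus a term of mass~$\eps$. Typical large avalanches have at most about $e^{3s}$ vertices, so it is enough to show that one step of~$P_s$ leaves any set of that size. We consider two cases. If~$\eps$ is not small on average, an operator Riccati inequality forces~$P_s$ to spread over exponentially large distances. If~$\eps$ is small on average, then~$P_s$ mostly evolves by free convolution, which spreads it quickly unless it is concentrated on the analogue of a subgroup of infinite index. In that situation the Riccati inequality pushes it across the cosets. These arguments move only a small part of the mass, and the key Lemma~\ref{l_flow} shows that the rest follows in bounded time.

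The letters $c,C$ stand for positive constants which may depend on~$G$ and may change from line to line. Constants that do not depend on~$G$ are called absolute.
\vspace{3mm}

Section~\ref{s_prelim} contains the graphical construction and the equation for~$P_s$. In Section~\ref{s_nash} we prove four estimates on Nash inequalities for~$P_s$. They are combined in Section~\ref{s_overlap} to give Theorem~\ref{t_overlap}, from which Theorems~\ref{t_main} and~\ref{t_window} are deduced in Section~\ref{s_main}.

\section{Preliminaries: the graphical construction, the two-point function and test functions}
\label{s_prelim}

\subsection{Graphical representation}
As long as at most~$n$ vertices have been resampled, $n$ consecutive steps which produce only values above~$t$ end the $t$-avalanche. Hence $\IE[\tau_t;R_t\le n]$ is locally bounded in~$t$, and a.s.\ $\tau_t$ is finite if and only if~$R_t$ is.

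We use the description of avalanches due to Meester and Znamenski~\cite{MZ04}; see also~\cite{Mas} and Proposition~2.1 of~\cite{Hen}. Run the $t$-avalanche, revealing only those values which are at most~$t$. If it ends, the fitnesses on its range are conditionally independent with law $t+\mathrm{Exp}(1)$. The smallest of them, say~$t'$, is at a uniform vertex~$y$ of the range, and $t'-t$ is exponential with rate~$R_t$. All other fitnesses exceed~$t'$, so what comes next is an independent $t'$-avalanche from~$y$. Consequently, until it becomes infinite, the process $(\xi_t,\tau_t)_{t\ge0}$ can be constructed as follows.
\begin{itemize}
\item[(G)] Every vertex~$y$ has an independent Poisson clock of rate~$1$. A ring at level~$t$ is marked with an independent copy $(\tilde\xi^y_t,\tilde\tau^y_t)$ of the range and duration of a $t$-avalanche from~$y$. Start from $(N[o],1)$. When the clock of a vertex~$y$ of the current range rings, replace $(\xi,\tau)$ by $(\xi\cup\tilde\xi^y_t,\tau+\tilde\tau^y_t)$.
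\end{itemize}

Let $t_*=\sup\{t:\IE\tau_t<\infty\}$. The equality $t_*=t_c$ will come out of the proof.

\begin{lem}
\label{l_basic}
We have $t_*>0$. For $t<t_*$ all moments of~$\tau_t$ are finite, and
\begin{equation}
\label{def_s}
\IE\tau_t=e^{s},\qquad \IE R_t^2\le K^2e^{3s},\qquad\text{where }s=s(t):=\int_0^t\chi_{t'}\,dt'.
\end{equation}
Moreover, $s(t)\to\infty$ as $t\uparrow t_*$.
\end{lem}
\begin{proof}
For $t'>t$, a $t'$-avalanche is a succession of $t$-avalanches. Each of these leaves on average at most $(t'-t)\chi_t$ values in $(t,t']$, and each but the first uses up one such value. Comparison with a branching process and Wald's identity give
\[
\IE\tau_{t'}\le\frac{\IE\tau_t}{1-(t'-t)\chi_t}\qquad\text{if }(t'-t)\chi_t<1.
\]
Since $R_t\le K\tau_t$, this shows that $t_*>0$, and that $\IE\tau_t$ is unbounded on $[0,t_*)$ if $t_*<\infty$. By~(G), $\frac{d}{dt}\IE\tau_t=\chi_t\IE\tau_t$, an identity going back to~\cite{PMB,MZ04}. So $\IE\tau_t=e^s$ and $s\to\infty$ (the latter is obvious if $t_*=\infty$).

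For $\varphi(\tau)=\tau\min(\tau,L)^{k-1}$, (G) gives $\frac d{dt}\IE\varphi(\tau_t)\le k2^kK\,\IE\tau_t\,\IE\varphi(\tau_t)$. Applying Gronwall's lemma and letting $L\to\infty$, we get $\IE\tau_t^k<\infty$. Finally, (G) gives $\frac d{dt}\IE R_t^2\le3\chi_t\IE R_t^2$.
\end{proof}

Until the end of Section~\ref{s_overlap} we use $s\in[0,\infty)$ as the parameter and call it \emph{time}. In particular, we write $\eps_s$ for the overlap.

\subsection{The two-point function}
By a \emph{kernel} we mean a $\Gamma$-invariant function~$A$ on $G\times G$ with $\sum_y|A(o,y)|<\infty$. By~\eqref{mtp} this sum, the \emph{mass} of~$A$, bounds the norm of~$A$ as an operator on $\ell^2(G)$, and Markov kernels are doubly stochastic. Put
\[
P(x,y)=\chi^{-1}\IP[y\in\xi^x],\qquad Q=\tfrac12(P+P^*),\qquad J(y,z)=\chi^{-1}\IP[y,z\in\xi]\,P(y,z),
\]
and let~$H$ be the kernel with $H(o,z)=\sum_yJ(y,z)$. Clearly,
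\begin{equation}
\label{J_bound}
J(y,z)\le\min\big(P(o,y),P(o,z)\big)P(y,z).
\end{equation}
Hence $0\le H\le P$ entrywise. The mass of~$H$ is $\eps=\chi^{-1}\IE\ip{1_\xi}{P1_\xi}$. By~(G),
\[
\frac d{dt}\IP[z\in\xi_t]=\sum_y\IP[y\in\xi_t,\ z\notin\xi_t]\,\IP[z\in\xi^y_t]=\chi^2(P^2-H)(o,z).
\]
The right-hand side is continuous in~$t$ as an element of $\ell^1(G)$, by dominated convergence. Denoting $d/ds$ by a prime, we obtain
\begin{equation}
\label{flow}
\chi'=(1-\eps)\chi,\qquad P'=P^2-H-(1-\eps)P .
\end{equation}

\begin{lem}
\label{l_energy}
There is $\kappa=\kappa(G)>0$ such that for all $s\ge1$, all $\Gamma$-invariant pseudometrics~$\Delta$ on~$G$ and all neighbours~$x$ of~$o$,
\[
\kappa\,\Delta(o,x)\le2\sum_zP_s(o,z)\Delta(o,z).
\]
\end{lem}
\begin{proof}
Suppose that the clock of~$x$ rings before level~$t$. Starting from the mark of its first ring and using the later rings of all clocks, we build a copy of~$\xi^x_t$ inside~$\xi_t$. So $P(o,z)\ge\kappa P(x,z)$, where~$\kappa$ is the value of $1-e^{-t}$ at $s=1$. Now multiply the inequality $\Delta(o,x)\le\Delta(o,z)+\Delta(x,z)$ by $\kappa P(x,z)$ and sum over~$z$.
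\end{proof}

\subsection{Test functions}
A \emph{test function} is a nonnegative $f\in\ell^1(G)$ with $\|f\|_2=1$. Define
\[
u_s(\ell)=\sup_f\big(\ip f{P_sf}-e^{-\ell}\|f\|_1^2\big)^+\in[0,1],\qquad\ell\in\R,
\]
the supremum being over test functions. This is a variant of the spectral profile~\cite{GMT}. It is nondecreasing in~$\ell$, it vanishes for $\ell\le0$, and it is the best nonnegative constant in the Nash inequality
\begin{equation}
\label{nash}
\ip h{P_sh}\le u_s(\ell)\|h\|_2^2+e^{-\ell}\|h\|_1^2,\qquad h\ge0 .
\end{equation}
Taking $h=1_\xi$ and using~\eqref{def_s} and $\chi\ge K$, we get
\begin{equation}
\label{eps_u}
\eps_s\le u_s(\ell)+Ke^{3s-\ell}.
\end{equation}

By unimodularity, the Haar measure of~$\Gamma$ can be normalized so that $\int h(\gamma x)\,d\gamma=\sum_yh(y)$ for all $x\in G$ and $h\ge0$. For $f\in\ell^2(G)$ let $\hat f_x\in L^2(\Gamma)$ be the function $\gamma\mapsto f(\gamma x)$. With a test function~$f$ we associate
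\[
\phi(x,y)=\ip{\hat f_x}{\hat f_y}\in[0,1],\qquad\psi(x,y)=1-\phi(x,y)=\tfrac12\|\hat f_x-\hat f_y\|^2 .
\]
Thus $\sqrt\psi$ is an invariant pseudometric. For a kernel~$A$ we have $\sum_yA(x,y)\hat f_y=\widehat{(Af)}_x$. It follows that
\begin{equation}
\label{phi}
\sum_yA(x,y)\phi(x,y)=\ip f{Af},\qquad\Big\|\sum_yA(x,y)\hat f_y\Big\|=\|Af\|_2,\qquad\sum_y\phi(x,y)=\|f\|_1^2 .
\end{equation}
We will also need that, for every integer $m\ge1$,
\begin{equation}
\label{nash_power}
\sum_zP_s(o,z)\phi(o,z)^m\le u_s(\ell)+e^{-\ell}\sum_z\phi(o,z)^m .
\end{equation}
To see this, apply~\eqref{nash} to $h(x)=f(x)f(\gamma_2x)\cdots f(\gamma_mx)$ and integrate over $\gamma_2,\dots,\gamma_m$. The integral of $h(x)h(y)$ is $f(x)f(y)\phi(x,y)^{m-1}$, and it remains to use the first identity in~\eqref{phi}.

\section{Nash inequalities for the two-point function}
\label{s_nash}
We state four lemmas and then prove them. The first two hold without any assumption on growth.

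\begin{lem}
\label{l_flow}
Fix $s\ge0$ and $\ell\in\R$, and let $U(r)=u_{s+r}(\ell-2r)$ for $r\ge0$.
\begin{itemize}
\item[(i)] The function $U$ is locally Lipschitz and nonincreasing.
\item[(ii)] For almost every~$r$ we have $U'\le U(U-1+\eps_{s+r})$.
\item[(iii)] For every $\lambda\in(0,\frac12]$ there is $L(\lambda)<\infty$, depending only on~$\lambda$ and~$G$, such that if $s\ge1$ and $U(0)\le1-\lambda$, then $U(L(\lambda))\le\lambda$.
\end{itemize}
\end{lem}

The next lemma says that overlap in the past makes $P_s$ spread out. Put
\[
b_s=\int_0^s\exp\Big(\int_0^r\eps_q\,dq\Big)dr,\qquad\delta_s=(\ln b_s)',\qquad\rho_s=\big\lfloor\sqrt{b_s/K}\big\rfloor .
\]
Since $s\le b_s\le sb_s'$ and $b''=\eps b'$, we have
\begin{equation}
\label{delta}
\rho_s\to\infty,\qquad\delta_s\ge1/s,\qquad(\ln\delta_s)'=\eps_s-\delta_s .
\end{equation}

\begin{lem}
\label{l_riccati}
For every $s>0$ and every test function~$f$,
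\[
\psi(x,y)\le\frac6{\delta_s}\big(1-\ip f{P_sf}\big)\qquad\text{whenever }\dist(x,y)\le\rho_s .
\]
\end{lem}

Call a time~$s$ \emph{confined} if there is a $\Gamma$-invariant partition of~$G$ into infinitely many classes such that $P_s(o,\cdot)$ gives mass at least~$\frac9{10}$ to the class of~$o$.

\begin{lem}
\label{l_growth}
There are absolute constants $k_0\ge5$ and~$D_0$ such that, if $\inf_nn^{-D_0}v_G(n)>0$, then the following holds for some $k_1=k_1(G)\ge k_0$. Let $s\ge1$ and $u_s(\ell)\le\frac12$. If $k=k_1$, or if $k=k_0$ and~$s$ is not confined, then
\[
u_s(\ell+800\ln k)\le1-k^{-4}.
\]
\end{lem}

\begin{lem}
\label{l_confined}
Let $s$ be confined, with $\rho_s\ge1$ and $\delta_s\ge\lambda$ for some $\lambda\in(0,1]$. If $u_s(\ell)\le\frac12$, then
\[
u_s\Big(\ell+\ln\frac{\rho_s}{640}\Big)\le1-\frac\lambda{200}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l_flow}]
We have $U=\sup_f\Phi_f^+$, where $\Phi_f(r)=\ip f{P_{s+r}f}-e^{2r-\ell}\|f\|_1^2$. Only test functions with $\|f\|_1^2\le e^\ell$ matter, and for these the derivatives $\Phi_f'$ are uniformly bounded and equicontinuous on compact intervals. So~$U$ is locally Lipschitz.

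Fix $r>0$ at which~$U$ is differentiable. If $U(r)=0$, then $U'(r)=0$. Otherwise let~$f$ run through a sequence with $\Phi_f(r)\to U(r)$; the notation $o(1)$ refers to this sequence. Since $U\ge\Phi_f$ to the left of~$r$, equicontinuity gives $U'(r)\le\Phi_f'(r)+o(1)$. With all kernels taken at time $s+r$, put
\[
a=\ip f{Pf},\qquad w=e^{2r-\ell}\|f\|_1^2,\qquad\beta=\|(P-Q)f\|_2^2,
\]
\[
e_1=\sum_zH(o,z)\phi(o,z),\qquad e_2=\sum_z(P-H)(o,z)\psi(o,z).
\]
These numbers are nonnegative, $a-w=U+o(1)$, and $e_2=1-\eps-a+e_1$.

\emph{Proof of (i) and (ii).} The quadratic form
\[
\mathcal N(h)=U\|h\|_2^2+e^{2r-\ell}\Big(\sum_xh(x)\Big)^2-\ip h{Qh}
\]
is nonnegative on nonnegative functions. Also $\mathcal N(f)=o(1)$, and $\mathcal N(Qf)\le2$ because $\|Qf\|_1=\|f\|_1$. Expanding $\mathcal N(f+\zeta Qf)\ge0$ for small $\zeta>0$, we find
\begin{equation}
\label{euler}
\|Qf\|_2^2\le Ua+w+o(1).
\end{equation}
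Next, $\ip f{P^2f}=\ip{P^*f}{Pf}=\|Qf\|_2^2-\beta$. So~\eqref{flow} and~\eqref{euler} give
\begin{align}
U'&\le\|Qf\|_2^2-\beta-e_1-(1-\eps)a-2w+o(1)\nonumber\\
&\le a(U-1+\eps)-w-\beta-e_1+o(1).\label{U1}
\end{align}
Substituting $a=U+w+o(1)$ and using $U-1+\eps\le1$, we get~(ii). On the other hand, $U-1+\eps\le a-1+\eps+o(1)=e_1-e_2+o(1)$, so~\eqref{U1} also yields
\begin{equation}
\label{U2}
U'\le-\big(w+\beta+(1-a)e_1+ae_2\big)+o(1).
\end{equation}
This proves~(i).

\emph{Proof of (iii).} It is enough to find $\eta=\eta(\lambda,G)>0$ such that $U'(r)\le-\eta$ whenever $\lambda\le U(r)\le1-\lambda$; then $L(\lambda)=1/\eta$ works. Suppose that $U'(r)>-\eta$ at such a point, with $\eta\le\lambda/8$. Below, the constants in $O(\cdot)$ depend only on~$\lambda$. Fix~$f$ far enough along the sequence. By~\eqref{U2}, $w\le2\eta$, so that $\lambda/2\le a\le1-\lambda/2$, and then $\beta,e_1,e_2=O(\eta)$. By~\eqref{euler}, $\|Qf-af\|_2^2=\|Qf\|_2^2-a^2=O(\eta)$. Therefore
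\begin{equation}
\label{eigen}
\|P^*f-af\|_2=O(\sqrt\eta).
\end{equation}

Consider the kernel $\nu(x,y)=P(x,y)\psi(x,y)$, of mass $1-a$. We claim that $\nu(o,\cdot)$ hardly changes along a step of~$P$. Write
\begin{align}
J(y,z)-\nu(o,z)P(y,z)&=\phi(o,z)J(y,z)-\psi(o,z)\big(P(o,z)P(y,z)-J(y,z)\big),\label{J1}\\
J(y,z)-\nu(o,y)P(y,z)&=\phi(o,y)J(y,z)-\psi(o,y)\big(P(o,y)P(y,z)-J(y,z)\big).\label{J2}
\end{align}
By~\eqref{J_bound}, each right-hand side is a difference of two nonnegative terms. In~\eqref{J1} their sums over $(y,z)$ are~$e_1$ and~$e_2$, so~\eqref{J1} has $\ell^1$ norm $O(\eta)$. By~\eqref{phi} and~\eqref{eigen},
\[
\sum_yP(y,z)\phi(o,y)=\ip{\hat f_o}{\widehat{(P^*f)}_z}\le\phi(o,z)+O(\sqrt\eta).
\]
Also $\sum_z\nu(o,z)\phi(o,z)\le e_1+e_2$. Using~\eqref{J1}, we deduce that
\[
\sum_{y,z}\phi(o,y)J(y,z)\le O(\eta)+\sum_z\nu(o,z)\sum_yP(y,z)\phi(o,y)=O(\sqrt\eta).
\]
This bounds the first term on the right of~\eqref{J2}. The left-hand sides of~\eqref{J1} and~\eqref{J2} have the same sum, so the second term has sum $O(\sqrt\eta)$ as well. Subtracting~\eqref{J1} from~\eqref{J2} proves the claim:
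\begin{equation}
\label{nu_flat}
\sum_{y,z}P(y,z)\,|\nu(o,y)-\nu(o,z)|=O(\sqrt\eta).
\end{equation}

On an infinite graph this is impossible. The argument is in the spirit of the fact that an almost idempotent measure is close to a compact subgroup (cf.~\cite{Fou}). Define an invariant pseudometric with values in $[0,1]$ by
\[
\Delta(y,z)=\frac1{2(1-a)}\sum_x|\nu(x,y)-\nu(x,z)|=1-\frac1{1-a}\sum_x\min\big(\nu(x,y),\nu(x,z)\big).
\]
By~\eqref{mtp} and~\eqref{nu_flat}, $\bar\Delta:=\sum_zP(o,z)\Delta(o,z)=O(\sqrt\eta)$. For any $y,z$, the triangle inequality, the bound $\nu\le P$ and~\eqref{mtp} give
\[
(1-a)\big(1-\Delta(y,z)\big)\Delta(y,z)\le\sum_x\min\big(\nu(x,y),\nu(x,z)\big)\big(\Delta(x,y)+\Delta(x,z)\big)\le2\bar\Delta .
\]
Hence, if~$\eta$ is small enough, $\Delta$ takes no value in $[\frac14,\frac34]$. By Lemma~\ref{l_energy}, for small~$\eta$ we also have $\Delta<\frac14$ on the edges of~$G$. Induction on the distance now shows that $\Delta<\frac14$ everywhere. But $\Delta(o,z)\to1$ as $z\to\infty$, because~$\nu$ is invariant and summable. This contradiction proves~(iii).
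\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_riccati}]
Let $W=I-Q$, and let $\succeq$ be the usual order on symmetric operators on $\ell^2(G)$. For every real $h\in\ell^2(G)$ we have $\ip h{P^2h}\le\|Qh\|_2^2$. Since $P-H$ has mass $1-\eps$, we also have $\ip h{Hh}\ge\ip h{Qh}-(1-\eps)\|h\|_2^2$. So~\eqref{flow} implies the Riccati inequality
\[
W'\succeq-Q^2+Q-(1-\eps)I+(1-\eps)Q=\eps W-W^2 .
\]
The equation $Y'=\eps Y-Y^2$ with $Y_0=W_0$ is solved by
\[
Y_s=b_s'W_0(I+b_sW_0)^{-1}=\delta_s(I-T_s),\qquad T_s:=(I+b_sW_0)^{-1}.
\]
With $M=\frac12(W+Y-\eps I)$, we have $(W-Y)'+M(W-Y)+(W-Y)M\succeq0$. Let~$X$ solve $X'=MX$, $X_0=I$. Then $X^*(W-Y)X$ is nondecreasing and starts from~$0$. As~$X$ is invertible, $W_s\succeq\delta_s(I-T_s)$.

Put $\theta=\ip f{W_sf}/\delta_s$ and $h=T_sf$. Since $I\succeq T_s\succeq0$ and $b_sW_0T_s=I-T_s$,
\[
\|f-h\|_2^2\le\theta,\qquad\frac1{2K}\sum_{y\in N[x]}\|\hat h_x-\hat h_y\|^2=\ip h{W_0h}\le\frac\theta{b_s}.
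\]
Here we used that $P_0(x,\cdot)$ is uniform on $N[x]$. If $\dist(x,y)\le\rho_s$, summing along a shortest path gives $\|\hat f_x-\hat f_y\|\le2\sqrt\theta+\sqrt{2\theta}$, and so $\psi(x,y)\le6\theta$.
\end{proof}

For Lemma~\ref{l_growth} we need the following consequence of Corollary~1.4 of Tessera and Tointon~\cite{TT}. For Cayley graphs it is due to Breuillard, Green and Tao~\cite{BGT}.

\begin{theo}[\cite{TT}]
\label{t_TT}
For every $d>0$ there are $n_0$ and~$d'$, depending only on~$d$, such that the following holds. If a connected, locally finite, vertex-transitive graph~$G'$ satisfies $v_{G'}(n)\le n^dv_{G'}(1)$ for some $n\ge n_0$, then $\sup_{m\ge1}m^{-d'}v_{G'}(m)<\infty$.
\end{theo}

\begin{proof}[Proof of Lemma~\ref{l_growth}]
Take $n_0$ and~$d'$ from Theorem~\ref{t_TT} with $d=800$, and let $D_0=d'+1$. Choose an integer $k_0\ge\max(n_0,5)$ such that $k^{796}e^{-k/3}\le\frac18$ for all $k\ge k_0$, and an integer $k_1\ge k_0$ with $k_1^2>4/\kappa$.

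Suppose that the conclusion fails. Then there is a test function with
\[
\sum_zP(o,z)\psi(o,z)\le k^{-4},\qquad\sum_z\phi(o,z)\le k^{796}e^\ell .
\]
Form a new graph on the vertices of~$G$ by joining distinct $x,y$ whenever $\psi(x,y)\le1/(2k^2)$. It is locally finite and $\Gamma$-invariant, so the component~$G'$ of~$o$ is vertex-transitive.

Apply~\eqref{nash_power} with $m=k^3$. Since $\phi^m\ge1-m\psi$, its left-hand side is at least~$\frac34$. Outside the unit ball of~$G'$ we have $\phi^{m-1}\le e^{-k/3}$. Therefore
\[
\tfrac14e^\ell\le\sum_z\phi(o,z)^m\le v_{G'}(1)+k^{796}e^{-k/3}e^\ell ,
\]
and $v_{G'}(1)\ge e^\ell/8$. As $\sqrt\psi$ is a pseudometric, $\phi(o,\cdot)\ge\frac12$ on the ball of radius~$k$ in~$G'$. So $v_{G'}(k)\le2k^{796}e^\ell\le k^{800}v_{G'}(1)$, and by Theorem~\ref{t_TT} the graph~$G'$ has polynomial growth of degree at most~$d'$.

It follows that the new graph has infinitely many components. Indeed, otherwise there would be an~$r$ such that every $G$-ball of radius~$r$ meets~$G'$. By invariance, vertices of~$G'$ at $G$-distance at most $2r+1$ are at bounded $G'$-distance. So we would have $v_G(n)\le v_G(r)v_{G'}(r'n)$ for some~$r'$ and all~$n$, contrary to $D_0>d'$.

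The components form an invariant partition, and by Markov's inequality $P(o,\cdot)$ gives mass at most $2/k^2\le\frac1{10}$ to the complement of~$G'$. So~$s$ is confined, which leaves only the case $k=k_1$. Let~$\Delta$ be the indicator that two vertices lie in different components. Some neighbour of~$o$ in~$G$ lies outside~$G'$, so Lemma~\ref{l_energy} gives $\kappa\le4/k_1^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_confined}]
Write $\rho=\rho_s$. It suffices to show that every test function with $\ip f{Pf}\ge1-\lambda/200$ has $\|f\|_1^2\ge\rho e^\ell/640$. For a class~$E$ of the partition, let $f_E=f1_E$, and call $w_E=\|f_E\|_2^2$ its \emph{weight}. The weights sum to~$1$.

The part of~$P$ which joins different classes has mass at most~$\frac1{10}$. Hence $\sum_E\ip{f_E}{Pf_E}\ge\frac45$. Call~$E$ \emph{wide} if $\|f_E\|_1^2\ge e^\ell w_E/10$. We always have $\ip{f_E}{Pf_E}\le w_E$, and~\eqref{nash} improves this to $\frac35w_E$ if~$E$ is not wide. So the wide classes have total weight at least~$\frac12$.

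Next we show that most of the weight is in classes with $w_E\le4/\rho$. There are classes arbitrarily far from~$o$. By transitivity, for every vertex~$x$ and every $j\ge1$ there is therefore a class at distance exactly~$j$ from~$x$. Define a Markov kernel~$M$ as follows. Given~$x$, choose~$j$ uniformly in $\{1,\dots,\rho\}$, and then choose~$y$ uniformly among the vertices such that both~$y$ and its class are at distance~$j$ from~$x$. Each class can be reached with only one value of~$j$, so $M(x,E)\le1/\rho$. By Jensen's inequality,
\[
\|1_EM^*f\|_2^2\le\sum_xM(x,E)f(x)^2\le1/\rho .
\]
On the other hand, \eqref{phi} and Lemma~\ref{l_riccati} give
\[
\|f-M^*f\|_2^2\le2\big(1-\ip f{Mf}\big)\le\tfrac{12}{200}.
\]
If $w_E>4/\rho$, then $\|1_E(f-M^*f)\|_2^2\ge w_E/4$. So such classes have total weight less than~$\frac14$.

Thus the wide classes with $w_E\le4/\rho$ have total weight at least~$\frac14$. For each of them, $\|f_E\|_1\ge\sqrt{e^\ell w_E/10}\ge w_E\sqrt{\rho e^\ell/40}$. Summing over these classes gives $\|f\|_1\ge\sqrt{\rho e^\ell/640}$.
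\end{proof}

\section{Proof of Theorem~\ref{t_overlap}}
\label{s_overlap}
For $i=0,1$ put
\[
L_i=8\ln k_i,\qquad\eta_i=\frac1{16k_i^4L_i},\qquad\text{and let}\qquad D=\max(D_0,100/\eta_0).
\]
The constant~$D$ is absolute, as it does not involve~$k_1$. Assume~\eqref{growth}, and define
\[
g(s)=2s+\sup\{\ell:u_s(\ell)\le\tfrac12\}\in[0,\infty].
\]
A finite supremum is attained, since $u_s$ is lower semicontinuous. By Lemma~\ref{l_flow}~(i), $g$ is nondecreasing. By Lemma~\ref{l_flow}~(iii), for $s\ge1$ and $\lambda\le\frac12$,
\begin{equation}
\label{g_amp}
u_s(\ell)\le1-\lambda\quad\text{implies}\quad g(s+L(\lambda))\ge2s+\ell .
\end{equation}
Let $L_*=L(\eta_0/36)$. We claim that for all large~$S$,
\begin{equation}
\label{speed}
g(S+L_*)\ge25S-C .
\end{equation}
In proving this we may assume that~$g$ is finite.

\paragraph{Large average overlap.} Suppose that $\int_0^S\eps_s\,ds>\eta_0S$. Then $\ln b_S\ge\eta_0S-1$. So, after the time at which $\ln b$ reaches $\eta_0S/2$, it still increases by at least $\eta_0S/3$ before time~$S$. Hence there is $s\in[1,S]$ with $b_s\ge e^{\eta_0S/2}$ and $\delta_s\ge\eta_0/3$.

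By Lemma~\ref{l_riccati}, a test function with $\ip f{P_sf}\ge1-\eta_0/36$ has $\phi(o,\cdot)\ge\frac12$ on the ball of radius~$\rho_s$, so that $\|f\|_1^2\ge v_G(\rho_s)/2$. Therefore $u_s(\ell)\le1-\eta_0/36$ for $\ell=\ln(v_G(\rho_s)/2)$. By~\eqref{growth}, $\ell\ge D\eta_0S/4-C\ge25S-C$, and~\eqref{speed} follows from~\eqref{g_amp}.

\paragraph{Small average overlap.} Suppose now that $\int_0^S\eps_s\,ds\le\eta_0S$. Put $\lambda=\eta_1e^{-L_1}$ and $L_2=L(\lambda/200)$. Fix $s_0\ge1$ such that $\ln(\rho_s/640)\ge100L_2$ for all $s\ge s_0$. For $i=0,1$, call a time~$s$ \emph{$i$-quiet} if
\[
\int_s^{s+L_i}\eps_r\,dr\le\tfrac12k_i^{-4}.
\]
For $i=0,1,2$, call it \emph{$i$-good} if $g(s+L_i)\ge g(s)+100L_i$.

If~$s$ is $i$-quiet and $u_s(\ell)\le1-k_i^{-4}$, then $g(s+L_i)\ge2s+\ell$. Indeed, otherwise the function~$U$ of Lemma~\ref{l_flow} exceeds~$\frac12$ on $[0,L_i]$. Part~(ii) of that lemma then gives $(1-U)'\ge\frac12(1-U)-\eps$, whence $1-U(L_i)\ge\frac12k_i^{-4}e^{L_i/2}=\frac12$, a contradiction. We combine this observation with Lemma~\ref{l_growth}, and~\eqref{g_amp} with Lemma~\ref{l_confined}. For $s\ge s_0$ we obtain:
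\begin{itemize}
\item if~$s$ is $0$-quiet and not confined, then it is $0$-good;
\item if~$s$ is $1$-quiet, then it is $1$-good;
\item if~$s$ is confined and $\delta_s\ge\lambda$, then it is $2$-good.
\end{itemize}
So a time in $[s_0,S-\max_iL_i]$ which is not $i$-good for any~$i$ is of one of two kinds. Either it is not $0$-quiet, or it is not $1$-quiet and has $\delta_s<\lambda$.

By Fubini's theorem and Markov's inequality, the times of the first kind have measure at most $2k_0^4L_0\eta_0S=S/8$. If~$s$ is of the second kind, then $\delta_r<\eta_1$ for all $r\in[s,s+L_1]$, by~\eqref{delta}. Moreover, \eqref{delta} shows that $\delta\ge1$ at time~$1$, and that
\[
\int_1^S(\eps_r-\delta_r)1_{\{\delta_r<\eta_1\}}\,dr=\ln\min(\delta_S,\eta_1)-\ln\eta_1\le0 .
\]
Hence $\int_1^S\eps_r1_{\{\delta_r<\eta_1\}}\,dr\le\eta_1S$, and the times of the second kind have measure at most $2k_1^4L_1\eta_1S=S/8$.

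The good times in this interval thus have measure at least $\frac34S-C$. On the other hand,
\[
\int_0^{S-L_i}\big(g(s+L_i)-g(s)\big)\,ds\le L_i\,g(S),
\]
so for each~$i$ the $i$-good times in it have measure at most $g(S)/100$. Therefore $g(S)\ge25S-C$, and~\eqref{speed} is proved.

\paragraph{Conclusion.} By~\eqref{speed}, $u_{s/2}(11s)\le\frac12$ for all large~$s$. Let $U(r)=u_{s/2+r}(11s-2r)$. By~\eqref{eps_u},
\[
\eps_s\le U(s/2)+Ke^{-7s}.
\]
Parts (i) and~(iii) of Lemma~\ref{l_flow} show that $U(s/2)\to0$ as $s\to\infty$, so $\eps_s\to0$. For large~$s$ we then have $\eps\le\frac14$ on $[s/2,s]$, and part~(ii) gives $U'\le-U/4$. Thus $\eps_s\le Ce^{-s/8}$, which is the assertion since $e^s=\IE\tau_t$. \qed

\section{Proofs of Theorems~\ref{t_main} and~\ref{t_window}}
\label{s_main}
We prove both theorems with~$t_*$ in place of~$t_c$. Part~(iii) of Theorem~\ref{t_main} then shows that $t_c=t_*$, since $\tau_t$ is a.s.\ finite for $t<t_*$.

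\subsection{Below the threshold}
By~\eqref{flow}, $\chi=K\exp(s-\int_0^s\eps)$. So Theorem~\ref{t_overlap} gives
\[
\frac{\IE\tau_t}{\chi_t}\longrightarrow\alpha:=\frac1K\exp\Big(\int_0^\infty\eps_s\,ds\Big)\in[1/K,\infty).
\]
Also $\chi\to\infty$ and $\frac d{dt}\chi^{-1}=-1+\eps\to-1$. Hence $t_*<\infty$ and $\chi_t\sim1/(t_*-t)$. This proves part~(i) of Theorem~\ref{t_main}.

The next lemma identifies the limit familiar from multiplicative coagulation~\cite{MP}.

\begin{lem}
\label{l_moments}
There is $\sigma\ge0$ such that, as $t\uparrow t_*$,
\[
\frac{\IE R_t^{k+1}}{\chi_t^{2k+1}}\to\IE(\sigma Z)^{2k}\quad\text{for all }k\ge1,\qquad\text{and}\qquad\frac{\IE(\tau_t-\alpha R_t)^2}{\chi_t^3}\to0 .
\]
\end{lem}
\begin{proof}
Let $m_k=\IE R^k/\chi^{2k-1}$, $\tilde R_y=|\tilde\xi^y|$ and $I_y=|\xi\cap\tilde\xi^y|$. A ring at $y\in\xi$ changes~$R$ to $R+\tilde R_y-I_y$. So for $k\ge2$,
\begin{equation}
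\label{moments}
m_k'=\big(2-k+(2k-1)\eps\big)m_k+\sum_{j=1}^{k-2}\binom kjm_{j+1}m_{k-j}-\mathcal E_k,
\end{equation}
where $0\le\mathcal E_k\le k\chi^{-2k}\,\IE\sum_{y\in\xi}I_y(R+\tilde R_y)^{k-1}$. Dropping~$\mathcal E_k$ and using $\int\eps<\infty$, we see by induction that every~$m_k$ is bounded.

The ratios $y_k=e^{-(2k-1)s}\IE\tau^k$ are bounded too. Indeed, by~(G),
\[
(\IE\tau^k)'=\IE\tau^k+\chi^{-1}\sum_{j=1}^{k-1}\binom kj\IE[R\tau^j]\,\IE\tau^{k-j}.
\]
If $y_1,\dots,y_{k-1}$ are bounded, H\"older's inequality turns this into $y_k'\le-(2k-2)y_k+C(1+y_k^{1-1/k})$.

Since $I_y\le\tilde R_y$ and $R\le K\tau$, the Cauchy--Schwarz inequality and~\eqref{def_eps} now give
\begin{equation}
\label{error}
\IE\sum_{y\in\xi}I_y(\tau+\tilde\tau^y)^{k-1}\le(\eps\chi^2)^{1/2}\Big(\IE\sum_{y\in\xi}\tilde R_y(\tau+\tilde\tau^y)^{2k-2}\Big)^{1/2}\le C_k\sqrt\eps\,\chi^{2k}.
\end{equation}
In particular $\mathcal E_k\le C_k\sqrt\eps$, which decays exponentially in~$s$. By~\eqref{moments} and induction, each $m_k$ has a limit~$\mu_k$. We have $\mu_1=1$, we define $\sigma^2=\mu_2$, and the other limits are determined by
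\[
(k-2)\mu_k=\sum_{j=1}^{k-2}\binom kj\mu_{j+1}\mu_{k-j}.
\]
For $\mu(z)=\sum_{k\ge1}\mu_kz^k/k!$ this recursion reads $(2z-\mu)\,d\mu/dz=\mu$, which is solved by $z=\mu-\sigma^2\mu^2/2$. Therefore $\mu_{k+1}=(2k-1)!!\,\sigma^{2k}$, as claimed.

Finally, let $Y=\tau-\alpha R$. A ring at~$y$ adds $\alpha I_y$ and an independent copy of~$Y$ to it. So, by~\eqref{error} with $k=2$,
\[
(\IE Y^2)'\le\IE Y^2+2\chi^{-1}\IE[RY]\,\IE Y+C\sqrt\eps\,\chi^3=\IE Y^2+o(e^{3s}),
\]
because $\IE Y=o(\chi)$ and $\IE[RY]=O(\chi^3)$. Hence $\IE Y^2=o(e^{3s})$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_window}}
We will pass from $x<0$ to all~$x$ by analytic continuation. This requires two a priori bounds.

\begin{lem}
\label{l_apriori}
For every $x>0$ there is $C_x<\infty$ such that for all large~$n$ and all~$t$ with $|t-t_*|\le x/\sqrt n$,
\[
\IE\min(\tau_t,n)\le C_x\sqrt n,\qquad\IE[\tau_t;R_t\le n]\le C_x\sqrt n .
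\]
\end{lem}
\begin{proof}
Encode the $i$-th sampled fitness by a Bernoulli variable~$\omega_i$ with parameter $p=1-e^{-t}$, telling whether it is below~$t$, and by an independent uniform variable which ranks it among such fitnesses. The $t$-avalanche is a function of these variables, and this function does not depend on~$p$.

We argue as Newman~\cite{New} did for percolation. Let $V=\min(\tau,n)$. By optional stopping, the Cauchy--Schwarz inequality and Wald's identity,
\[
\frac d{dp}\IE V=\frac1{p(1-p)}\,\IE\Big[V\sum_{i\le KV}(\omega_i-p)\Big]\le\Big(\frac{K\,\IE V^2\,\IE V}{p(1-p)}\Big)^{1/2}\le C\sqrt n\,\IE V
\]
for~$t$ near~$t_*$. We know that $\IE\tau_t\le C\sqrt n$ for $t\le t_*-1/\sqrt n$, so the first bound follows from Gronwall's lemma. So does the second, since by~(G)
\[
\frac d{dt}\IE[\tau_t;R_t\le n]\le\IE[R_t;R_t\le n]\,\IE[\tau_t;R_t\le n]
\]
(in integrated form), and $\IE[R_t;R_t\le n]\le K\,\IE V$.
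\end{proof}

\paragraph{Positivity of $\sigma$.} If $\sigma=0$, then $\IE\tau_t^2=o(\chi_t^3)$ by Lemma~\ref{l_moments}. For fixed $y\in(0,1)$ and $t=t_*-y/\sqrt n$ we would get
\[
\IE\min(\tau_t,n)\ge\IE\tau_t-n^{-1}\IE\tau_t^2\sim\alpha\sqrt n/y .
\]
For small~$y$ this contradicts Lemma~\ref{l_apriori} with $x=1$. So $\sigma>0$.

\paragraph{The case $x<0$.} Let $t=t_*+x/\sqrt n$, so that $\chi_t\sim\sqrt n/|x|$. By Lemma~\ref{l_moments} and the method of moments, the law of $R_t/\chi_t^2$, biased by~$R_t$, converges to that of $\sigma^2Z^2$. Hence, for every $v>0$,
\[
\sqrt n\,\IP[R_t>vn]\longrightarrow|x|\,\IE\big[(\sigma Z)^{-2};\ \sigma^2Z^2>vx^2\big].
\]
The limit is continuous in~$v$, and an integration by parts shows that it equals $F(x)$ at $v=1$. By Chebyshev's inequality and Lemma~\ref{l_moments}, $\IP[|\tau_t-\alpha R_t|>\zeta n]=o(n^{-1/2})$ for every $\zeta>0$. Fix $M>\alpha$, and let $A_n$ be either of the events
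\[
\{\tau_t>\alpha n\}\qquad\text{and}\qquad\{R_t>n\}\cup\{\tau_t>Mn\}.
\]
We conclude that
\begin{equation}
\label{An}
\sqrt n\,\IP[A_n]\to F(x)
\end{equation}
for every $x<0$.

\paragraph{Analytic continuation.} The event~$A_n$ is determined by the first $\lceil Mn\rceil$ steps. With $N=K\lceil Mn\rceil$, the encoding above shows that its probability is a polynomial
\[
\Pi_n(p)=\sum_{j=0}^Na_{n,j}\,p^j(1-p)^{N-j}\qquad\text{with }a_{n,j}\ge0 .
\]
Let~$x$ range over a bounded subset of~$\mathbb C$, and put $z=1-\exp(-t_*-x/\sqrt n)$ and $p_*=1-e^{-t_*}\in(0,1)$. Then
\[
|z|+|1-z|=1+O(1/n),\qquad\bar p:=\frac{|z|}{|z|+|1-z|}=p_*+O(n^{-1/2}).
\]
On~$A_n$ we have $\tau_t>n/K$, so $\Pi_n(\bar p)=O(n^{-1/2})$ by Lemma~\ref{l_apriori}. Consequently,
\[
|\Pi_n(z)|\le\big(|z|+|1-z|\big)^N\,\Pi_n(\bar p)=O(n^{-1/2}).
\]
Thus the entire functions $x\mapsto\sqrt n\,\Pi_n(z)$ are locally uniformly bounded. They converge to~$F$ on the negative half-line, and~$F$ extends to an entire function. By Vitali's theorem, \eqref{An} holds for all real~$x$.

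This proves the theorem for the duration. For the range, Lemma~\ref{l_apriori} gives $\sqrt n\,\IP[\tau_t>Mn,\ R_t\le n]\le C_{|x|+1}/M$, and we let $M\to\infty$. \qed

\subsection{Proof of Theorem~\ref{t_main}}
Part~(i) was proved above, and part~(ii) is the case $x=0$ of Theorem~\ref{t_window}. For part~(iii), let $\theta(t)=\IP[\tau_t=\infty]$, a nondecreasing function. Note that $F(x)/x\to2/\sigma^2$ as $x\to\infty$. Since $\theta(t)\le\IP[\tau_t>\alpha n]$, Theorem~\ref{t_window} gives
\[
\limsup_{t\downarrow t_*}\frac{\theta(t)}{t-t_*}\le\frac{F(x)}x\qquad\text{for every }x>0 .
\]

For the lower bound we double the range repeatedly, as is done in~\cite{Hen1} for the one-sided model. By part~(ii), $\IP[R_t>v]\ge cv^{-1/2}$ for all $t\ge t_*$ and $v\ge1$. Fix a large~$x$, and put
\[
t_0=t_*+\frac x{\sqrt n},\qquad t_{j+1}=t_j+(j+1)\sqrt{\frac x{2^jn}},
\]
so that $t_j\le t_*+(x+12\sqrt x)/\sqrt n$ for all~$j$. Suppose that $2^jn<R_{t_j}<\infty$. The number of rings in $(t_j,t_{j+1}]$ at vertices of~$\xi_{t_j}$ whose mark has more than $2^{j+1}n$ vertices is Poisson, with mean at least $c(j+1)\sqrt x$. One such ring ensures that $R_{t_{j+1}}>2^{j+1}n$. Therefore
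\[
\theta\Big(t_*+\frac{x+12\sqrt x}{\sqrt n}\Big)\ge\IP[R_{t_0}>n]\Big(1-\sum_{j\ge1}e^{-cj\sqrt x}\Big).
\]
By Theorem~\ref{t_window} and the monotonicity of~$\theta$,
\[
\liminf_{t\downarrow t_*}\frac{\theta(t)}{t-t_*}\ge\frac{F(x)}{x+12\sqrt x}\Big(1-\sum_{j\ge1}e^{-cj\sqrt x}\Big).
\]
Letting $x\to\infty$ in both bounds proves~(iii), and with it $t_c=t_*$. \qed

\end{document}
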